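\documentclass{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title[Special Lagrangian fibrations without a curvature assumption]{Special Lagrangian fibrations on collapsed Calabi-Yau manifolds without a curvature assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Y. Zhang constructed special Lagrangian fibrations on regions of polarized Ricci-flat Calabi-Yau manifolds that are collapsed with bounded curvature. We show that, for bounded dimension and volume, a uniform curvature bound holds automatically outside a set of arbitrarily small volume. Outside this set, a fibration by small special Lagrangian tori exists wherever the holomorphic volume form is not exact on a small ball. The metric SYZ conjecture follows for degenerations with any number of parameters. We also prove Zhang's theorem, with no bound on the volume, under an integral curvature condition that holds at most points.
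\end{abstract}
\maketitle

\section{Introduction}

Special Lagrangian submanifolds form one of the calibrated geometries of Harvey and Lawson \cite{HL}, and their deformations are unobstructed \cite{Mc}. Strominger, Yau and Zaslow \cite{SYZ} predicted that a Calabi-Yau manifold near a large complex structure limit is fibred by special Lagrangian tori. According to \cite{GW} and \cite{KS}, the Ricci-flat metric should collapse along these tori. We are concerned with the question of when collapsing forces such a fibration to exist.

By a \emph{polarized Calabi-Yau $n$-manifold} we mean a closed connected Ricci-flat K\"ahler manifold $(M,\omega,J,g)$ of complex dimension $n$ with $[\omega]$ integral, together with a holomorphic volume form $\Omega$. We normalize $\Omega$ to have the same length as $dz_1\wedge\dots\wedge dz_n$ on $\mathbb C^n$. A real $n$-dimensional submanifold is special Lagrangian of phase $\theta$ if $\omega$ and ${\rm Im}\,e^{\sqrt{-1}\theta}\Omega$ vanish on it. A \emph{special Lagrangian torus fibration} on an open set $W\subset M$ is a smooth fibre bundle $W\to B$ whose fibres are special Lagrangian tori, with constant phase on each component of $W$. We write $i_g(p)$ for the injectivity radius and $\fint$ for an average.

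Our starting point is the following theorem, in which multiple fibres are allowed.

\begin{theorem}[Zhang \cite{Zh}]\label{zhang}
Given $n$ and $\sigma>1$, there is $\epsilon_0>0$ with the following property. Let $p$ be a point of a polarized Calabi-Yau $n$-manifold with $i_g(p)<\epsilon_0$. Suppose that $|K_g|\le1$ on $B_g(p,1)$ and that $\Omega$ is not exact on $B_g(p,\sigma i_g(p))$. Then some open set containing $B_g(p,\sigma i_g(p))$ carries a special Lagrangian fibration.
\end{theorem}

This theorem has two limitations. The first is the bound on the sectional curvature $K_g$. Zhang points out that such a bound was available for K3 surfaces \cite{CT}, but essentially not in higher dimensions. The second is that $\epsilon_0$ depends on $\sigma$, which excludes tori whose circles shrink at different rates.

Later work has treated one-parameter degenerations. The metric SYZ conjecture asks for a special Lagrangian torus fibration on almost all of the volume of a maximally degenerating family. Y. Li proved it for the Fermat family \cite{Li1} and reduced it to a problem in non-archimedean geometry \cite{Li2}; see \cite{HJMM} for further hypersurfaces. He recently proved it for every one-parameter maximal degeneration \cite{Li3}, using the valuatively independent bases of Blum and Liu \cite{BL}. For certain non-maximal degenerations of hypersurfaces, Li and Tosatti \cite{LT} obtained estimates for the metric on a region of almost full volume.

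Our main theorem applies uniformly to all polarized Calabi-Yau manifolds of bounded volume. It assumes nothing about the curvature, the injectivity radius or the shape of the collapse.

\begin{theorem}\label{main}
For any $n\in\mathbb N$, $V>0$ and $\delta>0$ there is $\epsilon=\epsilon(n,V,\delta)>0$ with the following property. Let $M$ be a polarized Calabi-Yau $n$-manifold with $\Vol(M)\le V$. Then there are a subset $G\subset M$ with $\Vol(G)\ge(1-\delta)\Vol(M)$, and a possibly empty open set $W\subset M$ with a special Lagrangian torus fibration, such that for every $p\in G$:
\begin{itemize}
\item[i)] $|\Rm|\le\epsilon^{-2}$ on $B_g(p,\epsilon)$;
\item[ii)] if $\Omega$ is not exact on $B_g(p,t)$ for some $t\le\epsilon$, then $B_g(p,\epsilon)\subset W$, and the fibre through $p$ has diameter at most $t/\epsilon$.
\end{itemize}
\end{theorem}

\begin{remark}
The hypothesis in ii) is necessary: if $p$ lies on a closed special Lagrangian submanifold of diameter less than $t$, then $\Omega$ is not exact on $B_g(p,t)$.

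The exceptional set is necessary too. When quartic surfaces acquire a node, the vanishing spheres lie in arbitrarily small balls and $\Omega$ has nonzero periods on them. The total space of a Lagrangian $T^2$-bundle is aspherical, so it cannot contain a sphere of self-intersection $-2$.
\end{remark}

Let $S^\circ$ be a dense Zariski open subset of a projective variety $S$. Let $\mathcal X\to S^\circ$ be a smooth projective family of connected $n$-folds with trivial canonical bundle, with a relatively ample line bundle. Each fibre is a polarized Calabi-Yau manifold by \cite{Ya}. We call $o\in S\setminus S^\circ$ a \emph{large complex structure limit} if every algebraic curve germ at $o$ with generic point in $S^\circ$ gives a maximal degeneration, that is, one whose essential skeleton has dimension $n$. Points of maximally unipotent monodromy on a normal crossing boundary are the standard examples.

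\begin{corollary}\label{syz}
Let $o$ be a large complex structure limit and let $\delta>0$. Then every fibre over a point of $S^\circ$ sufficiently close to $o$ carries a special Lagrangian torus fibration on an open set containing at least the fraction $1-\delta$ of its volume.
\end{corollary}

For $\dim S=1$ this is the theorem of \cite{Li3,BL}, whose results we do not use. For $\dim S>1$ the parameters may tend to the limit at unrelated rates, which a statement about individual curves does not cover.

Our last result contains Theorem \ref{zhang}, and its constants do not depend on the volume.

\begin{theorem}\label{uniform}
For any $n\in\mathbb N$ and $\sigma>1$ there are $\epsilon,C>0$, depending only on $n$ and $\sigma$, such that the following holds on every polarized Calabi-Yau $n$-manifold $M$.
\begin{itemize}
\item[i)] Suppose that $i_g(p)<\epsilon$, that $\Omega$ is not exact on $B_g(p,\sigma i_g(p))$, and that
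\begin{equation}\label{energy}
i_g(p)^4\sup_{0<r\le1}\fint_{B_g(p,r)}|\Rm|^2\le\epsilon .
\end{equation}
Then the conclusion of Theorem \ref{zhang} holds at $p$.
\item[ii)] For every $t>0$, the points with $i_g(p)<t$ at which \eqref{energy} fails form a set of volume at most $Ct^4\Vol(M)$.
\end{itemize}
\end{theorem}

\begin{remark}
We have not been able to decide whether $\epsilon$ in Theorem \ref{main} can be made independent of $V$. We also do not identify the limit of the metrics, which \cite{Li3} and \cite{LT} do in their settings.
\end{remark}

The proof of Theorem \ref{main} begins by covering most of $M$ with logarithmic coordinate charts, as Boucksom and Jonsson \cite{BJ} do for one parameter. The main step is to show that most points are at a definite Ricci-flat distance from the zeros and poles of the coordinates. For this we use peak sections and their gradient estimate, in the manner of Donaldson and Sun \cite{DS}. Their non-collapsing hypothesis is avoided by working on a ramified cover that unwinds the short circles. The weight for the $L^2$ estimate is an envelope with prescribed singularities, of the kind studied in \cite{Be,RW}. A non-archimedean counterpart of our bound on its contact set is used in \cite{Li3}.

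In \S2 we collect the results that we quote. The charts are constructed in \S3, and the metric is estimated on them in \S4. In \S5 we adapt the perturbation argument of \cite{Zh} to tori with arbitrary side lengths. Theorem \ref{main} and Corollary \ref{syz} are proved in \S6, and Theorem \ref{uniform} in \S7.

\section{Preliminaries}

\subsection{Analysis on Ricci-flat manifolds}
The following inequalities require no lower bound on the volume of balls.

\begin{theorem}[see \cite{SC}]\label{ric}
Let $M$ be a closed Riemannian $2n$-manifold with ${\rm Ric}\ge0$, and write $B_r=B_g(p,r)$.
\begin{itemize}
\item[i)] $\Vol(B_{2r})\le2^{2n}\Vol(B_r)$. The maximal function $\mathcal Mf(p)=\sup_r\fint_{B_r}|f|$ satisfies $\Vol\{\mathcal Mf>a\}\le C(n)a^{-1}\int_M|f|$.
\item[ii)] $\fint_{B_r}|f-\fint_{B_r}f|^2\le C(n)r^2\fint_{B_r}|\nabla f|^2$.
\item[iii)] If $f\ge0$ is continuous and $\Delta f\ge-ar^{-2}f$ weakly on $B_{2r}$, then $\sup_{B_r}f^\beta\le C(n,a,\beta)\fint_{B_{2r}}f^\beta$ for every $\beta>0$.
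\end{itemize}
\end{theorem}

\subsection{Holomorphic sections and envelopes}
Put $dd^c=\frac{\sqrt{-1}}{\pi}\partial\dbar$. On a polarized Calabi-Yau manifold we fix a Hermitian holomorphic line bundle $L$ with Chern form $\omega$. Then $\Vol(M)=(L^n)/n!\ge1/n!$, where $(L^n)$ is the degree. A local holomorphic section $s$ of $L^k$, $k\ge0$, satisfies $dd^c\log|s|=-k\omega$ away from its zeros. As ${\rm Ric}=0$, the Bochner formulas give
\begin{equation}\label{bochner}
\Delta|s|^2=2|\nabla s|^2-c_nk|s|^2,\qquad \Delta|\nabla s|^2\ge-C(n)k|\nabla s|^2
\end{equation}
(see \cite[\S2]{DS}). The mean curvature of $T^*M$ vanishes. Hence a nonzero local holomorphic section $s$ of $(\mathcal O\oplus(T^*M)^{\oplus n})\otimes L^k$ satisfies, as a distribution,
\begin{equation}\label{logbochner}
\Delta\log|s|^2\ge-c_nk .
\end{equation}

\begin{theorem}[H\"ormander, Demailly; see \cite{De}]\label{hor}
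Let $X$ be a Stein $n$-manifold with a K\"ahler form $\Theta$, not necessarily complete. Let $H$ be a line bundle with a singular Hermitian metric whose Chern current is at least $\Theta/2$. For every $\dbar$-closed $H$-valued $(n,1)$-form $\alpha$ in $L^2$ there is $\beta$ with $\dbar\beta=\alpha$ and $\|\beta\|_{L^2}\le C(n)\|\alpha\|_{L^2}$. The norms are taken with respect to $\Theta$.
\end{theorem}

\begin{theorem}[\cite{OT}]\label{ot}
Let $\phi$ be plurisubharmonic on a ball $B\subset\mathbb C^n$ with centre $0$ and radius at most $1$, with $\phi(0)>-\infty$. There is a holomorphic function $f$ on $B$ with $|f(0)|=e^{\phi(0)}$ and $\int_B|f|^2e^{-2\phi}\le C(n)$.
\end{theorem}

\begin{theorem}[{\cite[\S3]{Be}}]\label{berman}
Let $k\ge1$ be an integer and $f\in C^\infty(M)$. Let $P$ be the largest $k\omega$-plurisubharmonic function with $P\le f$. Then $P$ is continuous, $k\omega+dd^cf\ge0$ on $\{P=f\}$, and
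$$\int_{\{P=f\}}(k\omega+dd^cf)^n=k^n\int_M\omega^n .$$
\end{theorem}

\subsection{Semistable reduction}
The next theorem was conjectured in \cite{AK}. The control of the modified locus rests on \cite{ATW}.

\begin{theorem}[\cite{ALT}]\label{alt}
Let $X\to S$ be a surjective morphism of complex projective varieties, smooth with connected fibres over a dense open set $S^\circ$. There are a projective alteration $S'\to S$, a projective modification $X'$ of the main component of $X\times_SS'$, and a divisor $E\subset S'$ containing the preimage of $S\setminus S^\circ$, with the following properties.
\begin{itemize}
\item[i)] $S'$ and $X'$ are smooth, and $E$ and its preimage in $X'$ have simple normal crossings.
\item[ii)] $X'=X\times_SS'$ over $S'\setminus E$.
\item[iii)] Let $t_1,\dots,t_l$ be regular parameters at $o'\in S'$ that include local equations of the components of $E$. At each $x\in X'$ over $o'$ there are regular parameters $y_\nu$ and disjoint nonempty index sets $I_j$ with $t_j=\prod_{\nu\in I_j}y_\nu$ for $1\le j\le l$.
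\end{itemize}
\end{theorem}

The $y_\nu$ can be taken to be rational functions, since a unit in the equation for $t_j$ can be absorbed into one factor.

\section{Logarithmic charts}

\begin{definition}\label{chart}
Let $M$ be a polarized Calabi-Yau $n$-manifold with $\Vol(M)\le\Lambda$. A \emph{$\Lambda$-chart of rank $b$} consists of an open set $U\subset M$, numbers $T_1,\dots,T_b\ge1$, and rational functions $z_j=s_j/s_0$, where $s_0,\dots,s_n\in H^0(M,L^m)$ and $m\le\Lambda$, such that:
\begin{itemize}
\item[i)] $(z_1,\dots,z_n)$ maps $U$ biholomorphically onto
$$\{\,|\log|z_j||<T_j\ \text{ for } j\le b,\qquad |z_j|<1\ \text{ for } j>b\,\};$$
\item[ii)] with $\xi_j=T_j^{-1/2}\log z_j$ for $j\le b$ and $\xi_j=z_j$ for $j>b$, we have on $U$
$$\Omega=F\,d\xi_1\wedge\dots\wedge d\xi_n,\qquad \Lambda^{-1}\le|F|\le\Lambda .$$
\end{itemize}
We denote by $g_0=\sum|d\xi_j|^2$ the flat metric on $U$, and by $\omega_0$ its K\"ahler form.
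\end{definition}

The volume forms of $g$ and $g_0$ are comparable by ii), and each annulus in i) has $g_0$-area $4\pi$.

\begin{proposition}\label{cover}
Let $M_i$ be a sequence of polarized Calabi-Yau $n$-manifolds of volume at most $V$, and let $\delta>0$. After passing to a subsequence, there are $\Lambda$ and $J$ such that each $M_i$ has $J$ $\Lambda$-charts with the following properties.
\begin{itemize}
\item[i)] The complement of their union has volume at most $\delta$.
\item[ii)] All the numbers $T_j$ tend to infinity with $i$.
\item[iii)] The charts of rank $n$ are pairwise disjoint.
\end{itemize}
\end{proposition}

\begin{proof}
By Matsusaka's theorem and \cite{KM}, a fixed power of the polarization embeds all $M_i$ in a fixed $\mathbb P^N$, with finitely many Hilbert polynomials. Let $S$ be a minimal closed subset of the Hilbert scheme containing infinitely many terms of the sequence, and keep only those terms. Then $S$ is irreducible, and each proper closed subset contains only finitely many terms. Over a dense open set $S^\circ$ the universal family is smooth and, by semicontinuity, has a nowhere vanishing algebraic relative $n$-form.

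Apply Theorem \ref{alt} and lift the sequence to $S'$. We may assume that it converges to a point $o'$, and that no parameter $t_j$ vanishes along it. Write $\Omega_t$ for the relative form on the fibre over $t$, and put
$$\tau_j=-\log|t_j|\to\infty,\qquad \mathcal N(t)=\int|\Omega_t\wedge\overline\Omega_t| .$$

Let $x$ be a point over $o'$. Rescale the $y_\nu$ by constants so that they are coordinates near a closed polydisc $\Pi_x=\{|y_\nu|\le1\}$. This multiplies the $t_j$ by constants in the local equations, which affects none of the estimates below and which we suppress. The divisor of the relative form lies over $E$. Thus on $\Pi_x$ the form is a unit times $\prod y_\nu^{\alpha_\nu}$ times the standard relative logarithmic form. Here $\alpha_\nu\in\mathbb Z$, and $\alpha_\nu=0$ for $\nu\notin\bigcup I_j$. Set
$$\kappa_j=\min_{\nu\in I_j}\alpha_\nu,\quad I_j^0=\{\nu\in I_j:\alpha_\nu=\kappa_j\},\quad b_j=|I_j^0|-1,\quad b=\sum_j b_j .$$
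On the fibre over $t$, eliminate one variable from each $I^0_j$. Call the remaining $b$ variables indexed by $\bigcup I_j^0$ \emph{long}, and the other $n-b$ variables \emph{short}. Up to a factor bounded above and below,
\begin{equation}\label{local}
\Omega_t=\prod_jt_j^{\kappa_j}\bigwedge_{\rm long}d\log y_\nu\wedge\bigwedge_{\rm short}y_\nu^{e_\nu}dy_\nu ,\qquad e_\nu\in\mathbb Z_{\ge0}.
\end{equation}
For a long variable with $\nu\in I_j$, put $u_\nu=-\tau_j^{-1}\log|y_\nu|$. The vector $u$ lies in a product of standard simplices of dimensions $b_j$. By \eqref{local}, the contribution of $\Pi_x$ to $\mathcal N(t)$ is comparable to
$$m_x(\tau)=\prod_je^{-2\kappa_j\tau_j}\tau_j^{b_j}$$
whenever all $\tau_j$ are large. Moreover, we lose an arbitrarily small fraction of this contribution, uniformly in $t$, by restricting $u$ to a compact subset of the product of open simplices and the short variables to a compact subset of $\{0<|y_\nu|<1\}$.

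Cover the fibre over $o'$ by the interiors of finitely many $\Pi_x$ with distinct centres. Then $\mathcal N\asymp\sum_xm_x$. Along a subsequence, each ratio $m_x/\mathcal N$ either tends to zero or is bounded below. Discard the centres of the first kind.

For each remaining centre, cover the compact set of values of $u$, up to a null set, by disjoint cubes $\{|u_\nu-c_\nu|<\theta\}$ relatively compact in the product of open simplices. Cover the compact set of short variables by products of discs relatively compact in the punctured unit disc. For large $i$, the eliminated variables have modulus less than $1$ on each product of a cube with such discs. The product is therefore an open subset of $M_i$.

On this subset use the coordinates $z=e^{c_\nu\tau_j}y_\nu$, with $T=\theta\tau_j$, for the long variables. Normalize the discs affinely for the short ones. Each $y_\nu$ is a quotient of homogeneous polynomials on $\mathbb P^N$ with coefficients in $\mathbb C(S')$. So these coordinates are quotients of sections of a fixed power of $L$. By \eqref{local}, $|F|^2\asymp m_x/\mathcal N\asymp1$. We obtain $\Lambda$-charts satisfying i) and ii).

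If $b=n$, there are no short variables, so the charts with centre $x$ are disjoint. All $y_\nu$ tend to zero uniformly on them, so they shrink to $x$ in $X'$. This proves iii).
\end{proof}

\begin{lemma}\label{rank}
If the $M_i$ are the fibres over a sequence converging to a large complex structure limit, then all the charts can be taken of rank $n$.
\end{lemma}

\begin{proof}
Run the preceding proof with the given family in place of the universal one. Then $o'$ lies over $o$, and $l\ge1$. Let $x$ be a centre that was not discarded. Put $\kappa(x)=\sum_j\kappa_j$, and let $\kappa_*$ be the minimum of $\kappa$ over all the centres.

We first show that $\kappa(x)=\kappa_*$. The function $-\log\mathcal N$ is plurisubharmonic \cite{Gr}, so its average $h(\tau)$ over the arguments of the $t_j$ is convex. Since $\mathcal N\asymp\sum m_{x'}$, the asymptotic slope of $h$ in the direction $\mathbf 1=(1,\dots,1)$ is $2\kappa_*$. Fix $a>0$. We have $h\le-\log m_x+C$ whenever all $\tau_j$ are large, and $h\ge-\log m_x-C$ along the sequence. Thus, along the sequence,
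$$2a\kappa_*\ge h(\tau)-h(\tau-a\mathbf 1)\ge2a\kappa(x)-2C-o(1).$$
As $a$ is arbitrary, $\kappa(x)=\kappa_*$.

Now restrict $X'$ to the curve $t_1=\dots=t_l$. This is a logarithmically smooth model of a maximal degeneration. The cell of its dual complex at $x$ is the product of the simplices with vertex sets $I_j$. In barycentric coordinates $u_\nu$, the weight function on this cell is $\sum\alpha_\nu u_\nu$, up to a global constant. The essential skeleton is the locus where the weight is minimal \cite{BM}. It therefore contains the product of the simplices with vertex sets $I_j^0$, which is a cell of dimension $b$.

The essential skeleton of a Calabi-Yau degeneration has pure dimension \cite[\S4]{NX}, here equal to $n$. If $b<n$, our cell is a proper face of another cell of the skeleton. At a general point $x'$ of the corresponding stratum, the $\kappa_j$ are the same as at $x$, no $b_j$ is smaller, and some $b_j$ is larger. Then $m_{x'}/m_x\to\infty$. This contradicts $m_{x'}\le C\mathcal N\le C'm_x$.
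\end{proof}

\section{Estimates for the metric}

Fix a $\Lambda$-chart $U\subset M$ and $\varrho\in(0,1)$. Let $U'$ be the set of points of $U$ at $g_0$-distance more than $\varrho$ from the boundary of the model domain. Then
\begin{equation}\label{edge}
\Vol(U\setminus U')\le C(n,\Lambda)\varrho .
\end{equation}
In this section $c$ and $C$ are positive constants depending only on $n$, $\Lambda$ and $\varrho$. Constants implied by $O(\cdot)$ may depend on all the data, and are used only qualitatively.

Put $s_D=s_0^{n+1}s_1\cdots s_n$, a section of $L^{\mu}$ with $\mu=(2n+1)m$. Let $D$ be its zero set and $M^\circ=M\setminus D$. The function
$$q=\sum_{j\le b}T_j\log\big(1+|z_j|^{1/T_j}\big)+\frac12\sum_{j>b}\log(1+|z_j|^2)$$
is smooth and plurisubharmonic on $M^\circ$. The second derivative of $\log(1+e^x)$ is bounded below on $[-1,1]$, so
\begin{equation}\label{q}
dd^cq\ge c\,\omega_0\quad\text{on }U\cap M^\circ .
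\end{equation}
Also $q\le-n\log|s_0|+O(1)$. Hence $q+\log|s_D|$ is bounded above and extends to a $\mu\omega$-plurisubharmonic function on $M$. It follows that
\begin{equation}\label{trace}
\int_U\sum_j|d\xi_j|_g^2\le C\int_{M^\circ}dd^cq\wedge\omega^{n-1}\le C .
\end{equation}

Let $\chi\ge0$ be a cutoff function on the ball $\{|\xi|<\varrho\}\subset\mathbb C^n$, with compact support and equal to $1$ near $0$. Let $\gamma=n\chi\log(|\xi|/\varrho)$. Then $\gamma\le0$ and $dd^c\gamma\ge-C_1\omega_0$ for some $C_1=C_1(n,\varrho)\ge1$. By \eqref{q} we can fix a positive integer $A\le C$ such that the K\"ahler form
$$\Theta=\omega+A\,dd^cq\quad\text{on }M^\circ$$
satisfies $\Theta\ge2C_1\omega_0$ on $U\cap M^\circ$. Put $k_0=(A+4)\mu+1$, and let $k>k_0$ be an integer.

\begin{lemma}\label{weight}
There is a $k\omega$-plurisubharmonic function $\psi\le0$ on $M$ such that $\psi\le4\log|s_D|+O(1)$,
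$$k\omega+dd^c\psi\ge\Theta\ \text{ on }M^\circ,\qquad\text{and}\qquad \Vol\{\psi<0\}\le C/k .$$
\end{lemma}

\begin{proof}
The function $u=Aq+(A+4)\log|s_D|$ is $k_0\omega$-plurisubharmonic. It satisfies $u\le4\log|s_D|+O(1)$, and $k_0\omega+dd^cu=\Theta$ on $M^\circ$.

The $(k-k_0)\omega$-plurisubharmonic functions lying below $-u$ have averages bounded above. So they have a common upper bound $a$. Choose $f\in C^\infty(M)$ with $f\le-u$, such that $f=-u$ on $\{-u\le a+1\}$ and $f\ge a+1$ elsewhere. Let $P$ be the largest $(k-k_0)\omega$-plurisubharmonic function below $f$, and put $\psi=P+u$. Only the volume bound remains to be checked.

Since $P\le a$, we have $f=-u$ near the set $\{P=f\}$. On this set $\psi=0$, and by Theorem \ref{berman}
$$0\le(k-k_0)\omega+dd^cf=k\omega-\Theta\le k\omega .$$
The same theorem then gives $(k-k_0)^n\Vol(M)\le k^n\Vol\{\psi=0\}$. Thus $\Vol\{\psi<0\}\le nk_0k^{-1}\Vol(M)$.
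\end{proof}

Choose a positive integer $N$ with $N^2\ge T_j$ for all $j$. Adjoining $N$-th roots of $z_1,\dots,z_b$ defines an unramified cover of $M^\circ\cup U$ with group $(\mathbb Z/N)^b$. Let $\hat M$ and $\hat U$ be the preimages of $M^\circ$ and $U$. We keep the same notation for objects pulled back to the cover. The manifold $\hat M$ is affine, hence Stein. On $\hat U$ the periods of the $\xi_j$ have length at least $2\pi$. So each point over $U'$ is the centre of an embedded Euclidean ball of radius $\varrho$.

Let $\mathcal H$ be the space of holomorphic sections $s$ of $L^k$ on $\hat M$ with $\int_{\hat M}|s|^2|s_D|^{-8}<\infty$. We give it the \emph{unweighted} norm $\|s\|^2=\int_{\hat M}|s|^2$.

\begin{lemma}\label{peak}
If $\hat p$ lies over a point of $U'\cap\{\psi=0\}$, there is $s\in\mathcal H$ with $|s(\hat p)|=1$ and $\|s\|\le C$.
\end{lemma}

\begin{proof}
Let $B\subset\hat U$ be the Euclidean ball of radius $\varrho$ about $\hat p$. Transplant $\chi$ and $\gamma$ to $B$ and extend them by zero. If $e$ is a holomorphic frame of $L^k$ on $B$, then $\psi-\log|e|$ is plurisubharmonic. Theorem \ref{ot} gives a holomorphic section $s'$ on $B$ with
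$$|s'(\hat p)|=1,\qquad \int_B|s'|^2e^{-2\psi}\le C .$$

On $\hat M$, the metric $|\cdot|^2e^{-2\psi-2\gamma}$ on $L^k$ has Chern current at least $\Theta/2$. Apply Theorem \ref{hor} to $\dbar(\chi s'\Omega)$. The $L^2$ norm of an $(n,0)$-form does not depend on the K\"ahler metric. We therefore obtain a section $s''$ with $\dbar s''=s'\dbar\chi$ and
$$\int_{\hat M}|s''|^2e^{-2\psi-2\gamma}\le C\int_B|\dbar\chi|_\Theta^2\,|s'|^2e^{-2\psi-2\gamma}\le C,$$
where both integrals use the volume form of $g$. The last inequality holds because $\Theta\ge\omega_0$ and $\gamma$ is bounded on the support of $\dbar\chi$.

Since $e^{-2\gamma}$ is not integrable at $\hat p$, we have $s''(\hat p)=0$. The section $s=\chi s'-s''$ is holomorphic, with $|s(\hat p)|=1$ and $\int_{\hat M}|s|^2e^{-2\psi}\le C$. The two upper bounds for $\psi$ in Lemma \ref{weight} give $\|s\|\le C$ and $s\in\mathcal H$.
\end{proof}

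\begin{proposition}\label{tube}
Let $D_r=\{p\in M: d_g(p,D)\le r\}$. For $r<k^{-1/2}$,
$$\Vol(U'\cap D_r)\le C\big(k^{-1}+k^{n+1}r^2\big).$$
\end{proposition}

\begin{proof}
Decompose $\mathcal H$ orthogonally under the covering group. An eigenvector has the form $s=z^a\tilde s$, where $a\in(\frac1N\mathbb Z\cap[0,1))^b$ and $\tilde s$ is a holomorphic section of $L^k$ on $M^\circ$. The functions $|z^a|$, $|z^a|^{-1}$ and $|d\log z_j|$ are all $O(|s_D|^{-1})$. Therefore $\tilde s/s_D^3$ is square integrable and extends holomorphically to $M$. This has two consequences.

First, each of the $N^b$ eigenspaces has dimension at most $h^0(M,L^k)$. Fujita's inequality \cite{Fu} gives
\begin{equation}\label{fujita}
h^0(M,L^k)\le k^n(L^n)+n,
\end{equation}
so $\dim\mathcal H\le CN^bk^n$.

Second, for an eigenvector $s$ the functions $|s|$ and $|\nabla s|$ descend to $M^\circ$, where they are $O(|s_D|^2)$ and $O(|s_D|)$ respectively. We extend them continuously by zero on $D$. As $D$ has real codimension two, we may integrate the first formula of \eqref{bochner} to get $\int_M|\nabla s|^2\le Ck\int_M|s|^2$. The function $|\nabla s|^2$ is continuous and nonnegative, and satisfies the second formula wherever it is positive. It therefore satisfies that formula weakly on $M$.

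Let $p\in D_r$. Integrate along a shortest path from $p$ to $D$ and apply Theorem \ref{ric} iii). This gives
$$|s|^2(p)\le r^2\sup_{B_g(p,k^{-1/2})}|\nabla s|^2\le Cr^2\fint_{B_g(p,2k^{-1/2})}|\nabla s|^2 .$$
We integrate in $p$, using Fubini's theorem and volume doubling, and find
\begin{equation}\label{lip}
\int_{D_r}|s|^2\le Cr^2\int_M|\nabla s|^2\le Ckr^2N^{-b}\|s\|^2 .
\end{equation}

Let $\rho$ be the sum of $|s|^2$ over an orthonormal basis of eigenvectors. Then \eqref{lip} and the dimension bound give $\int_{D_r}\rho\le Ck^{n+1}r^2$. On the other hand $\rho(p)=\sup_{s\in\mathcal H\setminus0}|s(\hat p)|^2/\|s\|^2$ for $\hat p$ over $p$. So $\rho\ge c$ on $U'\cap\{\psi=0\}$ by Lemma \ref{peak}. The volume bound in Lemma \ref{weight} completes the proof.
\end{proof}

\begin{proposition}\label{metric}
For $\delta>0$ there are $r_0>0$ and $\Lambda_0,\Lambda_1,\dots$, depending only on $n$, $\Lambda$ and $\delta$, with the following property. Every $\Lambda$-chart $U$ has a subset $G_U$ with $\Vol(U\setminus G_U)\le\delta$ such that, for $p\in G_U$, the ball $B_{g_0}(p,r_0)$ is relatively compact in $U$, and on this ball
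\begin{equation}\label{bounds}
\Lambda_0^{-1}g_0\le g\le\Lambda_0g_0,\qquad |\nabla_{g_0}^jg|_{g_0}\le\Lambda_j\quad(j\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{edge} and Proposition \ref{tube} to choose $\varrho$, then $k$, and then $r\le1$, so that $U\setminus(U'\setminus D_r)$ has volume at most $\delta/2$.

The forms $d\xi_j$ are holomorphic on all of $M^\circ$. By \eqref{logbochner} with $k=0$, the function
$$v=\log\Big(1+\sum_j|d\xi_j|_g^2\Big)\ge0$$
is subharmonic there. Moreover $v=\log|\mathbf s|^2-\log|s_D|^2$, where $\mathbf s=s_D\cdot(1,d\xi_1,\dots,d\xi_n)$ is holomorphic on $M$. By \eqref{logbochner}, the Laplacian of each of these two terms is at least $-C$, and each has total mass zero. Hence $\Delta v$ is a measure on $M$ of total variation at most $C$. The heat regularizations $v_t=e^{t\Delta}v\ge0$ satisfy
$$\int_M(1+v_t)^{-3/2}|\nabla v_t|^2=2\int_M(1+v_t)^{-1/2}\Delta v_t\le C .$$
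By Fatou's lemma, $f=(1+v)^{1/4}$ satisfies $\int_{M^\circ}|\nabla f|^2\le C$.

Define
$$G_U=\{p\in U'\setminus D_r:\ f(p)\le R,\ \ \mathcal M(|\nabla f|^2)(p)\le R^2\}.$$
By \eqref{trace} and Theorem \ref{ric} i), we have $\Vol(U\setminus G_U)\le\delta$ for some $R=R(n,\Lambda,\delta)$.

Let $p\in G_U$, so that $B_g(p,r)\subset M^\circ$. Summing the Poincar\'e inequality over the balls $B_g(p,2^{-j}r)$ gives $\fint_{B_g(p,r)}f^2\le CR^2$. Apply Theorem \ref{ric} iii) to $1+v$ with $\beta=1/2$. We get $1+v\le CR^4$ on $B_g(p,r/2)$. Thus $g_0\le C'g$ on $U\cap B_g(p,r/2)$, where $C'=C'(n,\Lambda,\delta)$.

The closed $g_0$-ball of radius $\varrho$ about $p$ is compact in $U$. So a path from $p$ of $g$-length less than $r'=\min(r/2,\varrho/\sqrt{C'})$ cannot leave $U$, and $B_g(p,r')\subset U$. On this ball the bound $g_0\le C'g$ and the comparability of the volume forms give $g\le C''g_0$. Consequently $B_g(p,r')$ contains a $g_0$-ball about $p$ of definite radius.

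Lift $g$ to the Euclidean ball of that radius in the universal cover of $U$. It is a Ricci-flat K\"ahler metric uniformly equivalent to the Euclidean one. The interior estimates of Calabi and Evans-Krylov (see \cite[\S3]{HT}) bound all its derivatives on a smaller ball.
\end{proof}

\section{Local special Lagrangian fibrations}

On a chart of rank $b$, put
$$\mathrm{pr}=({\rm Re}\,\xi_1,\dots,{\rm Re}\,\xi_b,\xi_{b+1},\dots,\xi_n):U\to\mathbb R^b\times\mathbb C^{n-b}.$$
The fibres are flat tori with sides $2\pi T_j^{-1/2}$. Let $\ell$ be the longest side, with $\ell=0$ if $b=0$. The following argument is that of \cite[\S4]{Zh}, except that we perturb from the torus average of the Calabi-Yau structure. This makes the constants independent of the ratios of the sides.

\begin{proposition}\label{slag}
Let $U$ be a $\Lambda$-chart of rank $n$. Let $Q\subset\mathbb R^n$ and $r>0$, and let $Q_j$ be the open $jr$-neighbourhood of $Q$. Assume that $Q_5\subset\mathrm{pr}(U)$ and that \eqref{bounds} holds on $\mathrm{pr}^{-1}(Q_5)$. There is $C$, depending only on $n,\Lambda,r$ and the $\Lambda_j$, such that the following holds when $\ell\le C^{-1}$. Some open set $W$ with $\mathrm{pr}^{-1}(Q_1)\subset W\subset U$ has a special Lagrangian torus fibration whose fibres have diameter at most $C\ell$.
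\end{proposition}

\begin{proof}
Write $\xi=x+\sqrt{-1}y$, where $y$ lies in the flat torus $\mathbb T$. Let $\omega_*$ and $F_*$ be the averages of $\omega$ and $F$ under translation in $y$. The function $F_*$ is holomorphic and independent of $y$, hence constant. By \eqref{bounds} and the Cauchy estimates,
\begin{equation}\label{average}
\|\omega-\omega_*\|_{C^4}+\|F-F_*\|_{C^4}\le C\ell\quad\text{on }\mathrm{pr}^{-1}(Q_4).
\end{equation}
In particular $|F_*|\ge(2\Lambda)^{-1}$ for small $\ell$.

The periods of $\omega$ on the coordinate $2$-tori are integers of size at most $C\ell^2$, so they vanish. Thus the invariant $(1,1)$-form $\omega_*$ vanishes on the fibres of $\mathrm{pr}$. It follows that
$$\omega_*=\sum h_{jl}(x)\,dx_j\wedge dy_l,$$
with $h$ real symmetric and $\Lambda_0^{-1}\le h\le\Lambda_0$.

Fix $\alpha\in(0,1)$. We compute H\"older norms on the universal cover of $\mathbb T$. Let $\mathfrak B_1$ be the space of $C^{1,\alpha}$ maps $v:\mathbb T\to\mathbb R^n$ of mean zero. Let $\mathfrak B_2$ be the space of $C^{0,\alpha}$ pairs consisting of an exact $2$-form and a function of mean zero. For $x\in Q_3$ and $\|v\|<r/2$, put $\iota(y)=x+v(y)+\sqrt{-1}y$ and
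$$\mathfrak F(x,v)=\Big(\iota^*\omega,\ \ {\rm Im}\,\frac{\iota^*\Omega}{(\sqrt{-1})^nF_*\,dy_1\wedge\dots\wedge dy_n}\Big).$$
This lies in $\mathfrak B_2$, because $\iota$ is homotopic to a fibre of $\mathrm{pr}$. The zeros of $\mathfrak F$ are special Lagrangian tori of one fixed phase. The first two derivatives of $\mathfrak F$ are bounded by $C$.

Define $\mathfrak F_*$ in the same way from $\omega_*$ and $F_*d\xi_1\wedge\dots\wedge d\xi_n$. By \eqref{average}, $\mathfrak F-\mathfrak F_*$ and its first derivatives are bounded by $C\ell$. We have $\mathfrak F_*(x,0)=0$ for all $x$, and
$$\mathcal D_xv:=D_v\mathfrak F_*(x,0)v=\Big(d\big(\textstyle\sum h_{jl}(x)v_j\,dy_l\big),\ -{\rm div}\,v\Big).$$
In terms of the $1$-form $\sum h_{jl}v_jdy_l$, this is the operator $(d,d^*)$ of the flat metric $h(x)$ on $\mathbb T$. It is an isomorphism $\mathfrak B_1\to\mathfrak B_2$ by Hodge theory. The Schauder estimate on unit balls of $\mathbb R^n$ gives
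$$\|v\|_{C^{1,\alpha}}\le C\big(\|\mathcal D_xv\|_{C^{0,\alpha}}+\|v\|_{C^0}\big).$$
Since $v$ has mean zero, $\|v\|_{C^0}\le C\ell\|\nabla v\|_{C^0}$. Hence $\|\mathcal D_x^{-1}\|\le C$ for small $\ell$.

It follows that $v\mapsto v-\mathcal D_x^{-1}\mathfrak F(x,v)$ is a contraction of a ball of fixed small radius in $\mathfrak B_1$. Let $v_x$ be its fixed point. By uniqueness, the implicit function theorem and elliptic regularity, $v_x(y)$ is smooth on $Q_3\times\mathbb T$. From $\mathfrak F(x,v_x)=0$ and its derivative in $x$ we get
$$\|v_x\|_{C^{1,\alpha}}+\|\partial_xv_x\|_{C^{1,\alpha}}\le C\ell .$$

Thus $\Psi(x,y)=x+v_x(y)+\sqrt{-1}y$ is a local diffeomorphism. Suppose that $\Psi(x,y)=\Psi(x',y')$ with $x,x'\in Q_2$. Then $y=y'$ and $|x-x'|\le C\ell$, so the segment from $x$ to $x'$ lies in $Q_3$. Therefore $|x-x'|\le C\ell|x-x'|$, and $x=x'$.

Finally, for $x_0\in Q_1$ and $y\in\mathbb T$, the map $x\mapsto x_0-v_x(y)$ is a contraction of $\{|x-x_0|\le r/2\}$. Hence $W=\Psi(Q_2\times\mathbb T)$ contains $\mathrm{pr}^{-1}(Q_1)$. The required fibration is the first component of $\Psi^{-1}$.
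\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
If the conclusion holds on $M$ for one value of $\epsilon$, it holds for all smaller values. Suppose that the theorem is false, and choose $M_i$ on which the conclusion fails for $\epsilon=1/i$. We show that a fixed $\epsilon$ works along a subsequence.

Apply Proposition \ref{cover} with $\delta/(2\,n!)$. Then apply Proposition \ref{metric} with $\delta/(2J\,n!)$ to each of the $J$ charts. The union $G$ of the sets $G_U$ satisfies $\Vol(M_i\setminus G)\le\delta/n!\le\delta\Vol(M_i)$.

Put $r=r_0/6$. In every chart $\ell\to0$. So for large $i$, the bounds \eqref{bounds} hold on the full preimage of the $5r$-neighbourhood of $\mathrm{pr}(G_U)$. Apply Proposition \ref{slag}, with $Q=\mathrm{pr}(G_U)$, to each chart of rank $n$. These charts are disjoint, so we obtain a special Lagrangian torus fibration on the union $W$ of the resulting open sets.

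Let $p\in G_U$ and $t\le\epsilon\le r/\sqrt{\Lambda_0}$. By \eqref{bounds},
\begin{equation}\label{ball}
B_g(p,t)\subset B_{g_0}(p,\sqrt{\Lambda_0}\,t)\subset Z:=\mathrm{pr}^{-1}\big(B(\mathrm{pr}(p),r)\big).
\end{equation}
The curvature is uniformly bounded on $Z$. This proves i) for a small fixed $\epsilon$.

Suppose that $\Omega$ is not exact on $B_g(p,t)$. Then $H^n(Z,\mathbb C)\neq0$. Since $Z$ has the homotopy type of a $b$-torus, we have $b=n$. Hence $B_g(p,\epsilon)\subset Z\subset W$.

If $\sqrt{\Lambda_0}\,t<\ell/2$, then by \eqref{ball} the angle along the longest circle omits a value on $B_g(p,t)$. The ball then lies in an open set with the homotopy type of an $(n-1)$-torus, on which $\Omega$ is exact. Therefore $\ell\le2\sqrt{\Lambda_0}\,t$, and the fibre through $p$ has diameter at most $Ct$. Taking $\epsilon\le1/C$ gives ii) for all large $i$, a contradiction.
\end{proof}

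\begin{proof}[Proof of Corollary \ref{syz}]
Otherwise the conclusion fails on the fibres $M_i$ over some sequence converging to $o$. They all have the same volume. Construct $G$ and $W$ as above, using the charts of Lemma \ref{rank}. All these charts have rank $n$, so $G\subset W$. Thus $\Vol(W)\ge(1-\delta)\Vol(M_i)$ along a subsequence, a contradiction.
\end{proof}

\section{Estimates independent of the volume}

We deduce Theorem \ref{uniform} from two lemmas and Theorem \ref{zhang}. If $n=1$ the metric is flat, so we assume that $n\ge2$.

\begin{lemma}\label{l2}
Every polarized Calabi-Yau $n$-manifold satisfies $\fint_M|\Rm|^2\le C(n)$.
\end{lemma}

\begin{proof}
By Kodaira vanishing, $\chi(M,L^k)=h^0(M,L^k)$ for $k\ge1$. Apply \eqref{fujita} at $k=1,\dots,n+1$ and interpolate. Every coefficient of the Hilbert polynomial is then at most $C(n)(L^n)$ in absolute value. The coefficient of $k^{n-2}$ is $(c_2(M)\cdot L^{n-2})/(12(n-2)!)$. By Chern-Weil theory, this is a positive dimensional constant times $\int_M|\Rm|^2$.
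\end{proof}

\begin{lemma}\label{epsreg}
Let $(M_i,g_i,p_i)$ be pointed polarized Calabi-Yau $n$-manifolds with $\Vol(B_{g_i}(p_i,1))\ge c>0$. If $\int_{B_{g_i}(p_i,R)}|\Rm|^2\to0$ for every $R$, then $\sup_{B_{g_i}(p_i,R)}|\Rm|\to0$ for every $R$.
\end{lemma}

\begin{proof}
Consider any subsequential pointed Gromov-Hausdorff limit. The convergence is smooth on its regular set \cite{An,CC}, which is therefore flat. It suffices to show that there are no singular points.

Suppose there are. Among the singular iterated tangent cones, choose one, $Z$, with the largest Euclidean factor. It is a metric cone \cite{CC}, and by maximality it is smooth away from that factor. The factor is complex \cite{CCT} and has real codimension at least four \cite{CN}. The regular set of $Z$ is flat and carries a parallel holomorphic volume form. Hence
$$Z=\mathbb C^{n-m}\times\mathbb C^m/\Gamma,\qquad m\ge2,$$
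where $\Gamma\subset SU(m)$ is a nontrivial finite group acting freely on $S^{2m-1}$. We multiply the metrics by integers, move the base points and take a diagonal subsequence. We may then assume that $M_i\to Z$, with the hypotheses of the lemma still in force.

We now use the construction of \cite[\S3]{DS}. The regular set of $Z$ has fundamental group $\Gamma$. After multiplying the metrics by $|\Gamma|$, the polarizations therefore subconverge there to the trivial bundle with $|1|=e^{-a|x|^2}$, for a constant $a>0$. The sections $1,x_1,\dots,x_{n-m}$ can be cut off near infinity and near the singular set so that their $\dbar$ is arbitrarily small in $L^2$. Transplant them to $M_i$ and correct them by H\"ormander's estimate. This gives holomorphic sections $s_0,\dots,s_{n-m}$ that converge to the model sections smoothly on the regular set.

By \eqref{bochner} and Theorem \ref{ric} iii), these sections and their gradients are uniformly bounded on $B_{g_i}(p_i,3)$. So on this ball the strictly plurisubharmonic function $\phi=-\log|s_0|$ converges uniformly to $a|x|^2$. The holomorphic map $w=(s_j/s_0)_{j\ge1}$ has bounded gradient and converges uniformly to the projection onto $\mathbb C^{n-m}$.

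By Sard's theorem and the coarea formula, there are regular values $c_i$ of $w$ with $|c_i|<1/2$ such that
$$\Sigma_i=\{w=c_i,\ \phi\le a\}\cap B_{g_i}(p_i,3)\quad\text{satisfies}\quad\int_{\Sigma_i}|\Rm|^2\to0 .$$
For large $i$, $\Sigma_i$ is a compact Stein domain of complex dimension $m$. Along a subsequence, its boundary converges smoothly to a round $Y=S^{2m-1}/\Gamma$.

If $m=2$, we use the Chern-Simons argument of \cite{CCT}. The integral over $\Sigma_i$ of the second Chern form of $TM_i$ tends to zero. Modulo $\mathbb Z$, it tends to the Chern-Simons invariant of the flat bundle on $Y$ defined by $\Gamma\subset SU(2)$. This invariant is $\pm1/|\Gamma|$, a contradiction.

If $m\ge3$, we use an obstruction to Stein fillings known in contact topology (compare \cite{EKP}). By Morse theory, $\Sigma_i$ is obtained from $Y$ by attaching handles of index at least $m\geq 3$. So $\pi_1(\Sigma_i)=\pi_1(Y)=\Gamma$, and the classifying map $Y\to B\Gamma$ extends over $\Sigma_i$. The image of $[Y]$ in $H_{2m-1}(B\Gamma,\mathbb Z)$ must then vanish. But this group is cyclic of order $|\Gamma|$ and is generated by that image, again a contradiction.
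\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
If $i_g(p)<t$ and \eqref{energy} fails, then $\mathcal M(|\Rm|^2)(p)>\epsilon t^{-4}$. So ii) follows from Lemma \ref{l2} and Theorem \ref{ric} i).

Suppose that i) fails at points $p_i\in M_i$ with $\epsilon=1/i$, and put $\iota_i=i_{g_i}(p_i)$. Let $r_i$ be the largest $r\le\iota_i$ such that $|\Rm|\le r^{-2}$ on $B_{g_i}(p_i,r)$. The metrics $\lfloor r_i^{-2}\rfloor g_i$ have integral K\"ahler classes. Their unit balls at $p_i$ have volume bounded below, by volume comparison. By \eqref{energy}, the integral of $|\Rm|^2$ for these metrics tends to zero on balls of any fixed radius. Lemma \ref{epsreg} gives
$$r_i^2\sup_{B_{g_i}(p_i,Rr_i)}|\Rm|\to0\quad\text{for every }R .$$
The maximality of $r_i$ now forces $r_i=\iota_i$ for large $i$.

Let $\epsilon_0$ be the constant of Theorem \ref{zhang}. For large $i$, the metrics $\lfloor(\epsilon_0/2\iota_i)^2\rfloor g_i$ satisfy all the hypotheses of that theorem at $p_i$. Its conclusion is invariant under scaling, and this contradicts the choice of $p_i$.
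\end{proof}

\end{document}
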